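\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathcal X}
\newcommand{\m}{\mathfrak m}
\newcommand{\q}{\mathfrak q}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Conf}{Conf}

\begin{document}

\title[Formality in positive characteristic]{Formality of configuration spaces and arrangement complements in positive characteristic}
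\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the space of $n$ ordered points in the plane is formal over a field of positive characteristic if and only if $n\le3$. Salvatore had shown this in characteristic two. We also determine the line arrangements and the toric arrangements whose complement is formal over such a field. The obstruction comes from the circuits and the multiplicities of an arrangement of subtori in the character torus of the fundamental group.

The same method shows that the mod $p$ Galois cochains of $\C(x,y)$ are not formal, for every prime $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Arnol'd \cite{Ar} computed the cohomology of the space $\Conf_n(\C)$ of $n$ distinct ordered points in the plane. His relations hold among logarithmic forms, before passing to cohomology, and so $\Conf_n(\C)$ is formal in characteristic zero. This fact underlies the theory of finite type invariants of braids, and it has been extended to large classes of arrangements.

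\medskip

Differential forms say little about cochains with coefficients in $\F_p$. In this paper we decide the formality of $\Conf_n(\C)$ for all $n$ and all $p$, by an argument that applies to many other spaces. We first review what is known.

\subsection{Formality of arrangements}
A space $X$ is \emph{formal} over a commutative ring $R$ if $C^*(X;R)$ and $H^*(X;R)$ are joined by a zigzag of quasi-isomorphisms of associative dg algebras.

Complements of complex hyperplane arrangements are formal over $\Q$ by Brieskorn's work \cite{Br}. For toric arrangements, rational formality is due to De Concini and Procesi \cite{DP} in the unimodular case and to Dupont \cite{Du} in general. Callegaro, D'Adderio, Delucchi, Migliorini and Pagaria \cite{CDDMP} realized the integral cohomology ring of a toric arrangement as a ring of closed forms. They call this property formality over $\Z$. It is a statement about differential forms, and differs from the notion used here.

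\subsection{Positive characteristic}
For each odd prime $p$, Matei \cite{Ma} found a nonvanishing triple Massey product mod $p$ in the complement of a monomial arrangement that depends on $p$. Salvatore \cite{Sa} proved that $\Conf_n(\C)$ is not formal over $\F_2$ for $n\ge4$, by computing an obstruction class in Hochschild cohomology. In the opposite direction, Cirici and Horel \cite{CH} proved partial formality over $\F_p$, in a range that grows with $p$; see also \cite{CH2}. To our knowledge, the formality of $\Conf_n(\C)$ over $\F_p$ has remained open for $n\ge 4$ and $p$ odd.

There is a parallel problem in Galois cohomology. Answering a question of Positselski, Merkurjev and Scavia \cite{MS} showed that every field of characteristic different from $p$ has an extension whose mod $p$ Galois cochains are not formal. Their extensions are built to carry a particular Massey product obstruction.

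\subsection{Results}
Let $k$ be a field of characteristic $p>0$. We prove the following.
\begin{itemize}
\item The space $\Conf_n(\C)$ is formal over $k$ if and only if $n\le3$. For $n\ge4$, the pure braid group has a multiplicative expansion over a nonzero ring $R$ if and only if $R$ contains $\Q$ (Theorem~\ref{thm:conf}).
\item The group of a central hyperplane arrangement has an expansion over $k$ if and only if it is a direct product of free groups. In rank at most three, this is also equivalent to formality of the complement (Theorem~\ref{thm:hyp}).
\item The complement of a toric arrangement is formal over $k$ if and only if its distinct primitive characters, taken up to sign, are linearly independent modulo $p$ (Theorem~\ref{thm:toric}).
\item The mod $p$ Galois cochains of $\C(x_1,\dots,x_n)$ are formal if and only if $n\le1$ (Theorem~\ref{thm:galois}).
\end{itemize}

Our argument has a parallel in the method of \cite{CDDMP}. There an arrangement of subtori is treated one circuit at a time. On a finite covering a circuit becomes the group law of the torus, and the coverings needed are governed by the multiplicities. We consider the subtori of the character torus that come from maps onto free groups. Formality turns out to exclude circuits among these subtori, and to force their multiplicity to be prime to $p$. For toric arrangements, the separating coverings of \cite{CDDMP} give the converse.

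The comparison of local systems with their linearizations is modelled on the tangent cone theorem of Dimca, Papadima and Suciu \cite{DPS}. What we add is to compare \emph{pairs} of local systems. This identifies the cosets of the subtori as well as the subtori themselves. As in classical web geometry \cite{BB}, three families of cosets determine a group law, and in characteristic $p$ the multiplicative and additive laws are not isomorphic.

\subsection{Plan}
Section~\ref{s:basic} introduces expansions and pencils. In Section~\ref{s:laws} we obtain two group laws on characters from an expansion, and in Section~\ref{s:sep} we show that pencils have the same cosets for both. The general obstruction is derived in Section~\ref{s:circ}. Sections~\ref{s:toric}, \ref{s:hyp} and \ref{s:galois} treat toric arrangements, hyperplane arrangements and function fields.

\section{Basic definitions and notations}\label{s:basic}

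\subsection{Generalities}
Throughout, $k$ is a field of characteristic $p>0$. Spaces are connected and have the homotopy type of finite complexes. Until Section~\ref{s:galois}, $G$ denotes a finitely generated group.

\begin{remark}\label{rem:Z}
If $X$ is formal over $\Z$ and $H^*(X;\Z)$ is free, then $X$ is formal over every $\F_p$. Indeed, a cofibrant model maps quasi-isomorphically to both $C^*(X;\Z)$ and $H^*(X;\Z)$. All three complexes are torsion free, so these maps remain quasi-isomorphisms modulo $p$.
\end{remark}

\subsection{Expansions}
Let $I$ be the augmentation ideal of $RG$. We write $\gr RG=\bigoplus I^n/I^{n+1}$, and $\widehat{\gr}\,RG$ for its degree completion.

\begin{definition}
An \emph{expansion} of $G$ over $R$ is a group homomorphism $G\to(\widehat{\gr}\,RG)^\times$ of the form
\[
g\longmapsto 1+[g-1]+\text{terms of degree at least }2 .
\]
\end{definition}

An expansion over $R$ induces one over every $R$-algebra. Free groups have expansions over every ring, and therefore so do their direct products. An expansion over $k$ extends to an isomorphism from $k[[G]]:=\varprojlim kG/I^n$ to $\widehat{\gr}\,kG$, because it induces the identity on the associated graded algebras.

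The next lemma is standard, and holds over any field. We include the proof since we will need a variant of it.

\begin{lemma}\label{lem:formal}
If $X$ is formal over $k$, then $G=\pi_1(X)$ has an expansion over $k$.
\end{lemma}
\begin{proof}
Let $A$ be a dg algebra, and let $B=k\oplus\m_B$ be a finite-dimensional local algebra, not necessarily commutative. Denote by $D_A(B)$ the set of solutions $\omega\in A^1\otimes\m_B$ of $d\omega+\omega^2=0$, modulo the gauge action of $1+A^0\otimes\m_B$. A quasi-isomorphism induces an isomorphism of the functors $D_A$, in any characteristic \cite[\S8]{ELO}.

For $A=C^*(X;k)$ the equation says that $1+\omega$ is multiplicative on paths. So $D_A(B)$ is the set of local homomorphisms $k[[G]]\to B$ up to conjugation. For $A=H^*(X;k)$ it is the set of local homomorphisms $\widehat U\to B$ up to conjugation. Here $U$ is the tensor algebra of $H_1(X;k)$ modulo the quadratic relations dual to the cup product.

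If $X$ is formal these two functors are isomorphic. Apply the isomorphism to the projections of $k[[G]]$ and $\widehat U$ onto their quotients by the powers of the maximal ideals. Since units lift along surjections, we can choose compatible representatives. We obtain local homomorphisms $\theta\colon k[[G]]\to\widehat U$ and $\theta'\colon\widehat U\to k[[G]]$. By naturality, both compositions are inner modulo each power of the maximal ideal. Hence $\theta$ is an isomorphism, and $(\gr\theta)^{-1}\circ\theta$ is an expansion.
\end{proof}

\subsection{Pencils}
\begin{definition}
A \emph{pencil} on $G$ is a surjection $f\colon G\to F$ onto a free group of rank at least two. It is \emph{finite} if its kernel is finitely generated. We write
\[
L_f:=f^*H^1(F;k)\subseteq H^1(G;k).
\]
\end{definition}

\begin{remark}\label{rem:nori}
Let $M\to C$ be a surjective morphism of smooth complex varieties, all of whose fibres are smooth and connected. By \cite[Lemma 1.5]{No}, the map $\pi_1(M)\to\pi_1(C)$ is onto, and its kernel is the image of the fundamental group of a general fibre. If $C$ is $\PP^1$ minus at least three points, we therefore get a finite pencil.
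\end{remark}

\begin{example}\label{ex:run}
The group $H^1(\Conf_n(\C);k)$ has a basis $e_{ab}$, the classes of the functions $z_a-z_b$. For distinct $a,b,c$, the function $(z_a-z_b)/(z_a-z_c)$ maps $\Conf_n(\C)$ onto $\C\setminus\{0,1\}$ and defines a finite pencil. The corresponding subspace $L_{abc}$ is spanned by the differences of $e_{ab}$, $e_{ac}$ and $e_{bc}$. This will be our running example.
\end{example}

\section{Two group laws on characters}\label{s:laws}

In Sections~\ref{s:laws}--\ref{s:circ} we assume that $G$ has an expansion over $k$. We use it to identify $k[[G]]$ with $\widehat U$, where $U=\gr kG$. The algebra $U$ is a graded Hopf algebra, generated by the primitive elements $U_1=H_1(G;k)$.

A \emph{test ring} is a power series ring $S=k[[u_1,\dots,u_m]]$, with maximal ideal $\m$. A \emph{representation} over $S$ is a continuous homomorphism from $k[[G]]$ to a matrix algebra over $S$ that sends $I$ to matrices with entries in $\m$. A \emph{character} is a representation of rank one. We write $\X(S)$ for the set of characters and $\varepsilon$ for the augmentation.

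A representation $\varphi$ is determined by its values on $G$, and also by its values on $U_1$. Given $\alpha\in\X(S)$ and $c\in S^\times$, we obtain three new representations:
\begin{align*}
\alpha\varphi&\colon g\mapsto\alpha(g)\varphi(g) &&(g\in G),\\
\alpha+\varphi&\colon t\mapsto\alpha(t)\,\mathrm{Id}+\varphi(t)&&(t\in U_1),\\
c*\varphi&\colon t\mapsto c\,\varphi(t)&&(t\in U_1).
\end{align*}
The second is the tensor product of $\alpha$ and $\varphi$ for the coproduct of $U$. The third exists because $U$ is graded.

Thus $\X(S)$ has two abelian group laws. Both are natural in $S$ and have neutral element $\varepsilon$.
\begin{itemize}
\item Under multiplication, $\X(S)=\Hom(G,1+\m)$. This group is \emph{torsion free}, since $S$ is a local domain of characteristic $p$.
\item Under addition, $\X(S)$ is a subgroup of $H^1(G;k)\otimes\m$. This group is \emph{killed by $p$}.
\end{itemize}

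\begin{definition}
A pair of characters $(\rho,\rho')$ is \emph{linked} if there is a representation $\left(\begin{smallmatrix}\rho&*\\0&\rho'\end{smallmatrix}\right)$ with noncommutative image.
\end{definition}

This notion refers only to the algebra $k[[G]]$, so it is compatible with both laws.

\begin{lemma}\label{lem:twist}
If $(\rho,\rho')$ is linked, then so are $(\alpha\rho,\alpha\rho')$, $(\alpha+\rho,\alpha+\rho')$ and $(c*\rho,c*\rho')$, for all $\alpha\in\X(S)$ and $c\in S^\times$.
\end{lemma}
\begin{proof}
Each of the three operations multiplies a set of generating matrices by invertible scalars, or adds scalars to them. So it preserves triangularity and noncommutativity.
\end{proof}

\section{Separation}\label{s:sep}

Let $f\colon G\to F$ be a pencil with kernel $N$, and let $T_f(S)\subseteq\X(S)$ be the subtorus of characters that are trivial on $N$. Fix a basis $g_1,g_2,\dots$ of $F$. We define $\tau\in T_f(k[[s_1,s_2]])$ by
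\[
\tau(g_1)=1+s_1,\qquad\tau(g_2)=1+s_2,\qquad\tau(g_j)=1\quad(j>2).
\]
For a test ring $S$ we put $S'=S[[s_1,s_2]]$ and $\q=\m S'$, so that $S'/\q=k[[s_1,s_2]]$. We regard $\tau$ and the elements of $\X(S)$ as characters over $S'$.

\begin{lemma}\label{lem:linked}
For every $\beta\in T_f(S)$, the pair $(\beta\tau,\varepsilon)$ is linked over $S'$.
\end{lemma}
\begin{proof}
Send $g_j$ to the upper triangular matrix with diagonal $(\beta\tau(g_j),1)$ and with corner entry $s_1$ if $j=2$ and $0$ otherwise. The images of $g_1$ and $g_2$ do not commute, because $\beta\tau(g_1)\ne1$.
\end{proof}

The following condition says that, near $\tau$, the only characters linked with $\varepsilon$ are those of $T_f$.

\begin{definition}\label{def:sep}
The pencil $f$ is \emph{separated} if the following holds for every test ring $S$. Whenever $\sigma\in\X(S')$ reduces to $\tau$ modulo $\q$ and $(\sigma,\varepsilon)$ is linked, we have $\sigma\in T_f(S')$.
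\end{definition}

The next proof uses integrality in the way it is used in the theory of metabelian groups \cite{BS}.

\begin{proposition}\label{prop:sep}
Every finite pencil is separated.
\end{proposition}
\begin{proof}
Let $\sigma$ be as in Definition~\ref{def:sep}. A representation $\varphi$ that links $\sigma$ with $\varepsilon$ gives an action of $G$ on the fraction field $K$ of $S'$ by affine maps
\[
\varphi(g)\colon z\longmapsto\sigma(g)z+c(g),
\]
and $\varphi(G)$ is not abelian. Suppose that $\sigma(N)\ne1$. The commutator subgroup of $\varphi(N)$ consists of translations, and we regard it as a subgroup $V\subseteq K$.

Assume that $V=0$. Then $\varphi(N)$ is abelian and contains a map that is not a translation, so it fixes exactly one point. Since $N$ is normal, $G$ fixes this point too. Then $\varphi(G)$ is abelian, a contradiction.

Assume that $V\ne0$. Conjugation by $\varphi(g)$ multiplies translations by $\sigma(g)$. Hence $V$ is a module over the ring $O=\F_p[\sigma(N)]\subseteq S'$. It is finitely generated, by the commutators of a finite generating set of $N$. By normality we have $\sigma(g)V\subseteq V$ for all $g\in G$, so every $\sigma(g)$ is integral over $O$. Modulo $\q$ the ring $O$ maps to $\F_p$. It follows that $\tau(g_1)=1+s_1$ is algebraic over $\F_p$, which is false.
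\end{proof}

\begin{definition}
A multiplicative subgroup $P\subseteq\X(S)$ is \emph{common} if $\rho P=\rho+P$ for all $\rho\in\X(S)$.
\end{definition}

Taking $\rho\in P$, we see that a common subgroup is closed under addition. If $P$ and $Q$ are common, then
\[
\rho PQ=\bigcup_{a\in P}(\rho a+Q)=\rho+P+Q .
\]
Hence $PQ=P+Q$, and this subgroup is common.

\begin{proposition}\label{prop:common}
If $f$ is separated, then $T_f(S)$ is common for every test ring $S$.
\end{proposition}
\begin{proof}
Let $\rho\in\X(S)$ and $\beta\in T_f(S)$. Consider the characters
\[
\sigma=\rho\beta\tau-\rho,\qquad\sigma'=\rho^{-1}(\rho+\beta\tau)
\]
over $S'$. By Lemmas~\ref{lem:linked} and~\ref{lem:twist}, the pairs $(\sigma,\varepsilon)$ and $(\sigma',\varepsilon)$ are linked. Modulo $\q$ the characters $\rho$ and $\beta$ become trivial, so $\sigma$ and $\sigma'$ both reduce to $\tau$. Hence they lie in $T_f(S')$.

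Setting $s_1=s_2=0$, we find that $\rho\beta-\rho$ and $\rho^{-1}(\rho+\beta)$ lie in $T_f(S)$. These are the two required inclusions.
\end{proof}

\section{Circuits and multiplicities}\label{s:circ}

\subsection{Circuits}
We begin with a circuit of three terms.

\begin{lemma}\label{lem:web}
Let $P_1,P_2,Q\subseteq\X(S)$ be common subgroups such that $P_1\cap P_2$ and $P_1\cap Q$ are trivial. Then $P_1\cap P_2Q$ is trivial.
\end{lemma}
\begin{proof}
Let $a\in P_1$ and $a'\in P_1\cap P_2Q$. We claim that $aa'=a+a'$.

Choose $b\in P_2$ with $a'\in bQ=b+Q$. Both $ab$ and $a+b$ lie in
\[
aP_2\cap bP_1=(a+P_2)\cap(b+P_1).
\]
This set has only one element, so $ab=a+b$. Therefore $aa'$ and $a+a'$ both lie in the coset $abQ=a+b+Q$. They also lie in $P_1$, which meets each coset of $Q$ at most once. The claim follows.

By induction, the $n$-th power of $a'$ equals its $n$-th additive multiple. For $n=p$ this gives $(a')^p=\varepsilon$. The multiplicative group is torsion free, so $a'=\varepsilon$.
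\end{proof}

\begin{proposition}\label{prop:nocirc}
Let $f_1,\dots,f_r$ be finite pencils with pairwise distinct kernels. Then the product map $T_{f_1}(S)\times\dots\times T_{f_r}(S)\to\X(S)$ is injective.
\end{proposition}
\begin{proof}
Write $T_i=T_{f_i}(S)$ and $N_i=\ker f_i$. We first show that $T_i\cap T_j$ is trivial for $i\ne j$. We may assume that $N_i\not\subseteq N_j$. Then $f_j(N_i)$ is a nontrivial finitely generated normal subgroup of a free group, so it has finite index by Schreier's theorem. A character in $T_i\cap T_j$ thus has finite image, and is trivial.

If the product map is not injective, choose a relation with as few nontrivial factors as possible. After renumbering it reads $\beta_1\cdots\beta_l=\varepsilon$, with $\varepsilon\ne\beta_i\in T_i$ and $l\ge3$. Put $Q=T_3\cdots T_l$. By minimality, $T_1\cap Q$ is trivial. The subgroups $T_1$, $T_2$ and $Q$ are common by Propositions~\ref{prop:sep} and~\ref{prop:common}. But $\beta_1\in T_1\cap T_2Q$, which contradicts Lemma~\ref{lem:web}.
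\end{proof}

\begin{example}\label{ex:four}
In $H^1(\Conf_4(\C);\Z)$ we have the circuit
\[
(e_{12}-e_{13})+(e_{14}-e_{12})+(e_{13}-e_{14})=0 .
\]
Its terms come from the pencils $123$, $124$ and $134$ of Example~\ref{ex:run}. An integral class $e$ defines a character $g\mapsto(1+u)^{e(g)}$ over $k[[u]]$, so we obtain three nontrivial characters with trivial product. By Proposition~\ref{prop:nocirc} and Lemma~\ref{lem:formal}, $\Conf_4(\C)$ is not formal over $k$.
\end{example}

\subsection{Multiplicities}
Characters over test rings do not detect the $p$-torsion in an intersection of subtori. To control it we use the grading of $U$.

\begin{lemma}\label{lem:linear}
If $f$ is separated, then $T_f(S)=L_f\otimes\m$ inside $H^1(G;k)\otimes\m$.
\end{lemma}
\begin{proof}
A character in $T_f(S)$ is given by arbitrary values $1+v_j\in1+\m$ on the basis of $F$. Its restriction to $U_1$ is a vector of power series in the $v_j$, with coefficients in $k$. Since an expansion is the identity on $I/I^2$, the linear part of this vector is the isomorphism $f^*\colon H^1(F;k)\to L_f$.

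Choose a complement $L'$ of $L_f$ in $H^1(G;k)$. By the formal inverse function theorem, there is a power series $h=\sum_{d\ge2}h_d$ from $L_f$ to $L'$, with $h_d$ homogeneous of degree $d$, such that for all $S$
\[
T_f(S)=\{v+h(v)\mid v\in L_f\otimes\m\}.
\]

Let $\beta\in T_f(S)$, and work over the test ring $S[[u]]$. By Lemmas~\ref{lem:linked} and~\ref{lem:twist}, the character $(1+u)*(\beta\tau)$ is linked with $\varepsilon$. It reduces to $\tau$ modulo $\m$ and $u$, so it lies in $T_f$. Setting $s_1=s_2=0$ gives $(1+u)*\beta\in T_f(S[[u]])$.

Now take $\beta=v+h(v)$, where the coordinates of $v$ are the variables of $S$. We obtain $(1+u)^dh_d=(1+u)h_d$ for every $d\ge2$. Hence $h=0$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated group that has an expansion over a field $k$ of positive characteristic. Let $f_i\colon G\to F_i$, for $i=1,\dots,r$, be finite pencils with pairwise distinct kernels. Then the map
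\[
\bigoplus_{i=1}^rH^1(F_i;k)\longrightarrow H^1(G;k)
\]
is injective.
\end{theorem}
\begin{proof}
Take $S=k[[u]]$ and $T_i=T_{f_i}(S)$. These subgroups are common, so
\[
T_j\cap(T_1+\dots+T_{j-1})=T_j\cap T_1\cdots T_{j-1}.
\]
The right-hand side is trivial by Proposition~\ref{prop:nocirc}. By Lemma~\ref{lem:linear}, the sum of the spaces $L_{f_i}$ is therefore direct. Finally each $f_i^*$ is injective, because $f_i$ is onto.
\end{proof}

\section{Coverings and toric arrangements}\label{s:toric}

All our examples of formal spaces come from the next lemma.

\begin{lemma}\label{lem:equiv}
Let $D$ be a finite group of order prime to $p$, acting on spaces $Y_1,\dots,Y_d$ with $H^{\ge2}(Y_j;k)=0$. Then the dg algebra $C^*(Y_1\times\dots\times Y_d;k)^D$ is formal.
\end{lemma}
\begin{proof}
Let $V=H^1(Y_j;k)$. Let $\mathcal M_j$ be the free algebra on the vector space $\bigoplus_{n\ge1}V^{\otimes n}$, placed in degree one, with differential
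\[
d[v_1|\cdots|v_n]=-\sum_{i=1}^{n-1}[v_1|\cdots|v_i]\,[v_{i+1}|\cdots|v_n].
\]
This is the cobar construction of a tensor coalgebra. Its projection onto $k\oplus V=H^*(Y_j;k)$ is an equivariant quasi-isomorphism.

We construct an equivariant quasi-isomorphism $\mathcal M_j\to C^*(Y_j;k)$ by induction on $n$. For $n=1$ we choose cocycle representatives. For $n>1$ the image of $d[v_1|\cdots|v_n]$ is a $2$-cocycle, hence a coboundary, and we choose a primitive. All choices can be made equivariantly, since $kD$ is semisimple.

The cochains of a product are joined to the tensor product of the cochains by natural quasi-isomorphisms of dg algebras \cite{EM}. So the cochains of $\prod Y_j$ are joined to their cohomology by an equivariant zigzag. Taking invariants is exact, and the lemma follows.
\end{proof}

Let $T=(\C^*)^d$, with character lattice $\Lambda$. A \emph{toric arrangement} $\A$ is a finite set of hypertori $\{\chi=b\}$, where $\chi\in\Lambda$ is primitive and $b\in\C^*$. Let $\chi_1,\dots,\chi_r$ be the characters that occur, listed once each up to sign. There are nonempty finite sets $Z_j\subset\C^*$ such that the complement of $\A$ is
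\[
M(\A)=\{t\in T\mid\chi_j(t)\notin Z_j\text{ for all }j\}.
\]

\begin{theorem}\label{thm:toric}
The following are equivalent.
\begin{enumerate}
\item $M(\A)$ is formal over $k$.
\item $\pi_1(M(\A))$ has an expansion over $k$.
\item $\chi_1,\dots,\chi_r$ are linearly independent in $\Lambda/p\Lambda$.
\end{enumerate}
\end{theorem}
\begin{proof}
Lemma~\ref{lem:formal} shows that (1) implies (2).

Assume (2). Each fibre of $\chi_j\colon M(\A)\to\C^*\setminus Z_j$ is a nonempty Zariski open subset of a connected hypertorus. By Remark~\ref{rem:nori} we obtain finite pencils $f_j$. Let $b\in Z_j$. A meridian of $\{\chi_j=b\}$ survives under $f_j$ and is killed by $f_i$ for $i\ne j$, so the kernels are distinct.

The class of $\chi_j$ in $H^1(M(\A);k)$ is the pullback of a nonzero class in $H^1(\C^*\setminus Z_j;k)$. By Theorem~\ref{thm:main} these $r$ classes are linearly independent, and (3) follows.

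Assume (3). The $\chi_j$ are then independent over $\Z$. Their multiplicity $m$, the index of their span in its saturation, is prime to $p$. We use the separating covering of \cite[Proposition 5.3]{CDDMP}. Choose a complement $\Lambda_0$ of the saturation in $\Lambda$, and put
\[
\Lambda'=\Bigl\langle\frac{\chi_1}m,\dots,\frac{\chi_r}m\Bigr\rangle\oplus\Lambda_0\supseteq\Lambda .
\]
This inclusion defines a covering of $T$ whose deck group $D$ has order $m^{r-1}$. In the coordinates $y_j=\chi_j/m$, completed by a basis of $\Lambda_0$, the preimage of $M(\A)$ is
\[
M'=\prod_{j=1}^r\{y_j\in\C^*\mid y_j^m\notin Z_j\}\times(\C^*)^{d-r}.
\]
The group $D$ acts by translations, hence on each factor separately. Since $C^*(M(\A);k)=C^*(M';k)^D$, Lemma~\ref{lem:equiv} gives (1).
\end{proof}

\begin{example}
For $m\ge1$, the complement of $\{x=1\}\cup\{xy^m=1\}$ in $(\C^*)^2$ is formal over $k$ exactly when $p\nmid m$. The complement of the unimodular arrangement $\{x=1\}\cup\{y=1\}\cup\{xy=1\}$ is formal in no positive characteristic. By Remark~\ref{rem:Z}, the integral formality of \cite{CDDMP} thus does not extend to singular cochains.
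\end{example}

\section{Hyperplane arrangements and configuration spaces}\label{s:hyp}

Let $\A$ be a nonempty central arrangement of complex hyperplanes, with complement $M(\A)$. A \emph{multiple flat} is a subspace of codimension two contained in at least three hyperplanes of $\A$. Let $\Gamma(\A)$ be the bipartite incidence graph of the multiple flats and the hyperplanes.

We use the following theorem of Fan \cite{Fan}: if the incidence graph of the lines and the multiple points of an arrangement in $\PP^2$ has no cycles, then the fundamental group of the complement is a direct product of free groups. Infinite cyclic factors are allowed.

\begin{theorem}\label{thm:hyp}
The following are equivalent.
\begin{enumerate}
\item $\pi_1(M(\A))$ has an expansion over $k$.
\item $\Gamma(\A)$ is a forest.
\item $\pi_1(M(\A))$ is a direct product of free groups.
\end{enumerate}
These conditions hold if $M(\A)$ is formal over $k$. If $\A$ has rank at most three, they are equivalent to formality over $k$.
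\end{theorem}
\begin{proof}
Identify $H^1(M(\A);k)$ with $k^{\A}$ by evaluating on meridians. Projection from a multiple flat $X$ maps $M(\A)$ onto $\PP^1$ minus at least three points, and each fibre is a nonempty Zariski open subset of a hyperplane. By Remark~\ref{rem:nori} this gives a finite pencil.

The subspace $L_X$ of this pencil consists of the vectors that are supported on the hyperplanes containing $X$ and have sum zero. These subspaces are distinct, hence so are the kernels. An element of $\bigoplus_XL_X$ is a function on the edges of $\Gamma(\A)$ with sum zero at each flat. It maps to zero in $k^\A$ exactly when it also has sum zero at each hyperplane. Thus
\[
\ker\Bigl(\bigoplus_XL_X\to H^1(M(\A);k)\Bigr)=H_1(\Gamma(\A);k).
\]
By Theorem~\ref{thm:main}, (1) implies (2).

We have $M(\A)\cong\C^*\times\overline M$, where $\overline M$ is the projective complement. In rank at most two, $M(\A)$ is homotopy equivalent to a product of graphs, and all our assertions are clear. In higher rank, a generic plane section of $\overline M$ has the same fundamental group \cite{HL} and the same incidence graph. So (2) implies (3), by Fan's theorem. We noted in Section~\ref{s:basic} that (3) implies (1). Formality implies (1) by Lemma~\ref{lem:formal}.

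Finally, assume (2) and let $\A$ have rank three. We may take $\overline M\subset\PP^2$, and it suffices to show that $\overline M$ is formal. By Fan's theorem, the classifying space $Y$ of $\pi_1(\overline M)$ is a product of graphs, which is formal by Lemma~\ref{lem:equiv}. The classifying map $c\colon\overline M\to Y$ induces an isomorphism on $H^1$ and an injection on $H^2$. The ring $H^*(\overline M;k)$ is generated in degree one \cite{OS} and vanishes above degree two. Hence $c^*$ identifies it with $H^*(Y;k)/H^{\ge3}(Y;k)$.

We now use minimal $A_\infty$-models \cite{Ke}. The map $c$ gives a strictly unital $A_\infty$-morphism, with first component $c^*$, from the graded algebra $H^*(Y;k)$ to a minimal model of $C^*(\overline M;k)$. Its $n$-th component has degree $1-n$. If all inputs have positive degree and one has degree at least three, the output has degree at least three, and so it vanishes. The morphism therefore factors through $H^*(Y;k)/H^{\ge3}(Y;k)$, on which it is an $A_\infty$-isomorphism. Hence $\overline M$ is formal.
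\end{proof}

The implication from (3) to (2), obtained here along the way, is a theorem of Eliyahu, Liberman, Schaps and Teicher \cite{ELST}.

\begin{theorem}\label{thm:conf}
For every field $k$ of positive characteristic, $\Conf_n(\C)$ is formal over $k$ if and only if $n\le3$.

For $n\ge4$, the space $\Conf_n(\C)$ is not formal over $\Z$. Moreover, its fundamental group has an expansion over a nonzero commutative ring $R$ if and only if $\Q\subseteq R$.
\end{theorem}
\begin{proof}
The space $\Conf_n(\C)$ is the complement of the hyperplanes $z_a=z_b$. For $n\le3$ it is homotopy equivalent to a product of graphs, so it is formal by Lemma~\ref{lem:equiv}. For $n\ge4$ the incidence graph contains the cycle
\[
12-123-13-134-14-124-12,
\]
which corresponds to the circuit of Example~\ref{ex:four}. By Theorem~\ref{thm:hyp} there is no expansion over $k$, and the space is not formal over $k$. Remark~\ref{rem:Z} gives the statement over $\Z$.

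If $R$ does not contain $\Q$, it maps to a field of positive characteristic, so there is no expansion over $R$. If $\Q\subseteq R$, an expansion exists by rational formality and Lemma~\ref{lem:formal}.
\end{proof}

\begin{remark}
Our obstruction depends only on the fundamental group. It does not decide the formality of arrangements of rank at least four whose graph is a forest. Nor does it apply to configurations in $\mathbb R^d$ for $d\ge3$.
\end{remark}

\section{Rational function fields}\label{s:galois}

In this section $k=\F_p$ and $\K=\C(x_1,\dots,x_n)$. We denote by $G$ the absolute Galois group of $\K$. Cochains and representations are continuous.

Let $n\ge2$, and let $t$ be one of $x_1$, $x_2$, $x_1x_2$. Then $\K$ is the function field of $\PP^{n-1}$ over $\LL=\C(t)$, and we have a surjection $f\colon G\to G_\LL$ with kernel $N$. The maximal pro-$p$ quotient of $G_\LL$ is a free pro-$p$ group of infinite rank \cite{Se}. Choosing a basis of it, we define $T_f$ and $\tau$ as in Section~\ref{s:sep}. Lemma~\ref{lem:linked} holds as before.

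The group $N$ is no longer finitely generated, so we need a substitute for Proposition~\ref{prop:sep}. We use the lattice argument of Ribet \cite{Ri}.

\begin{proposition}\label{prop:galsep}
The map $f$ is separated, in the sense of Definition~\ref{def:sep}.
\end{proposition}
\begin{proof}
Let $\sigma$ be as in that definition, with nonabelian affine action $z\mapsto\sigma(g)z+c(g)$. Let $R$ be the localization of $S'$ at $\q$, and choose $g_0\in G$ with $\tau(g_0)\ne1$. Then $1-\sigma(g_0)$ is a unit of $R$. After conjugating by a translation we may assume that $c(g_0)=0$. The function $(1-\sigma(g_0))c$ is then continuous with values in $S'$.

Let $\mathfrak c\ne0$ be the ideal of $R$ generated by $c(G)$. Reduction gives a cocycle
\[
\bar c\colon G\longrightarrow\mathfrak c/\q\mathfrak c,
\]
with values in a vector space over $R/\q R$ on which $G$ acts through $\tau$. It is nonzero by Nakayama's lemma. Since it vanishes at $g_0$, it is not a coboundary. Its zero set is a subgroup, and is closed because ideals of $S'$ are closed.

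Let $\Delta$ be a prime divisor of $\PP^{n-1}_\LL$, and let $G_\Delta$ be a decomposition group. Its inertia subgroup lies in $N$. It is also central in $G_\Delta$, since $\C$ contains all roots of unity. The residue field of $\Delta$ is finitely generated over $\LL$, so $f(G_\Delta)$ is open in $G_\LL$. The character $\tau$ has infinite image, so there is $g\in G_\Delta$ with $\tau(g)\ne1$. For an inertia element $\gamma$, commutation with $g$ reads
\[
(\sigma(g)-1)\,c(\gamma)=(\sigma(\gamma)-1)\,c(g).
\]
Here $\sigma(g)-1$ is a unit and $\sigma(\gamma)-1\in\q$. Hence $\bar c(\gamma)=0$.

Projective space over $\overline\LL$ is simply connected. By purity of the branch locus, the inertia groups therefore generate $N$ topologically. Thus $\bar c$ descends to a cocycle on $G_\LL$.

Suppose that $\sigma(\gamma)\ne1$ for an inertia element $\gamma$ of some $\Delta$. Then $G_\Delta$ fixes the unique fixed point of $\gamma$, so it acts by commuting maps. With $g$ as above, we get
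\[
(\tau(g)-1)\,\bar c(h)=(\tau(h)-1)\,\bar c(g)\qquad(h\in G_\Delta).
\]
So $\bar c$ is a coboundary on $f(G_\Delta)$, and hence on an open normal subgroup $H$ of $G_\LL$. As $\tau$ is nontrivial on $H$, the coefficient module has no nonzero $H$-invariants. By the inflation--restriction sequence, $\bar c$ is a coboundary on $G_\LL$. This is a contradiction.

Therefore $\sigma$ is trivial on all inertia groups, and hence on $N$.
\end{proof}

\begin{theorem}\label{thm:galois}
For every prime $p$, the dg algebra $C^*(G;\F_p)$ of Galois cochains of $\C(x_1,\dots,x_n)$ is formal if and only if $n\le1$.
\end{theorem}
\begin{proof}
For $n\le1$ the cohomology vanishes above degree one, and the construction in Lemma~\ref{lem:equiv} proves formality. Let $n\ge2$, and suppose that $C^*(G;\F_p)$ is formal.

We repeat the proof of Lemma~\ref{lem:formal} with finite local algebras $B$. All conjugating groups are finite, so compatible representatives exist by compactness. We obtain an isomorphism between two profinite local algebras. One is the completed group algebra of the maximal pro-$p$ quotient of $G$. The other is the completed quadratic algebra whose local homomorphisms to $B$ are the elements $\omega\in H^1(G;\F_p)\otimes\m_B$ with $\omega^2=0$.

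Under this isomorphism, representations over a test ring correspond to matrix solutions of $\omega^2=0$ in the completed tensor product. If $\alpha$ is a scalar solution, then $(\omega+\alpha\,\mathrm{Id})^2=0$, because the cup product is anticommutative. So $\X(S)$ again has an additive law killed by $p$, and Lemma~\ref{lem:twist} holds. The proofs of Proposition~\ref{prop:common} and Lemma~\ref{lem:web} apply without change.

Take $S=\F_p[[u]]$. Let $P_1$, $P_2$ and $Q$ be the groups $T_f(S)$ for $t=x_1$, $x_2$ and $x_1x_2$ respectively. They are common by Propositions~\ref{prop:galsep} and~\ref{prop:common}. Any two of these three functions are part of a system of independent generators of $\K$ over $\C$, so $G$ surjects onto the product of the two corresponding Galois groups. Hence $P_1\cap P_2$ and $P_1\cap Q$ are trivial.

Let $\kappa_t\colon G\to\Z_p$ be the Kummer character of $t$. From $\kappa_{x_1x_2}=\kappa_{x_1}+\kappa_{x_2}$ we get
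\[
(1+u)^{\kappa_{x_1}}=(1+u)^{-\kappa_{x_2}}\,(1+u)^{\kappa_{x_1x_2}} .
\]
This is a nontrivial element of $P_1\cap P_2Q$, which contradicts Lemma~\ref{lem:web}.
\end{proof}

\end{document}
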